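\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{art}[thm]{}
\numberwithin{equation}{thm}

\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Ccal}{{\mathscr C}}
\newcommand{\Fcal}{{\mathscr F}}
\newcommand{\Kcal}{{\mathscr K}}
\newcommand{\et}{{\text{\rm\'et}}}
\newcommand{\proet}{{\text{\rm pro\'et}}}
\newcommand{\Spa}{{\rm Spa}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\RG}{R\Gamma}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{On direct images of Zhang's semipositive metrics}
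\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berndtsson proved that the $L^2$-metric on the adjoint direct image of a semipositive hermitian line bundle is semipositive. We prove the $p$-adic counterpart for Zhang's semipositive metrics. To a continuous metric on an ample line bundle $L$ over a smooth projective $p$-adic variety $X$, we attach a canonical norm on $H^0(X,\omega_X\otimes L)$. Our main result is that these norms vary continuously and semipositively in smooth families if the metric of $L$ is semipositive. They also satisfy the Ohsawa--Takegoshi extension theorem with the optimal constant $1$. As an application, the relative canonical bundle of a smooth family of canonically polarized $p$-adic varieties has a canonical semipositive metric. No assumption on the reduction is made.

\bigskip
\noindent MSC: Primary 14G40; Secondary 14G22, 14G45, 32U05
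\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Zhang's semipositive metrics \cite{Zha95} play the role of plurisubharmonic metrics at the finite places of a number field. Gubler and Martin \cite{GM19} developed their theory on analytic spaces over any non-archimedean field. They showed that semipositivity of model metrics is preserved by pull-backs, by minima and by pointwise limits. There is now a substantial pluripotential theory built on this notion, see for instance \cite{BFJ16,BE21,FGK,GR25,Wu26}.

In complex geometry, semipositivity is also preserved by a push-forward operation. Let $f\colon X\to S$ be a smooth projective family and let $L$ be a semipositive hermitian line bundle on $X$. Integration over the fibres defines the $L^2$-metric on $f_*(\omega_{X/S}\otimes L)$, and Berndtsson \cite{Ber09} proved that this metric is semipositive. This theorem is closely tied to the Ohsawa--Takegoshi extension theorem \cite{OT87} in its optimal form \cite{Blo13,GZ15}. The two results are the main tools for showing that metrics defined canonically on the fibres of a family are semipositive on the total space \cite{BP08,Tsu10}.

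Little of this is available in the non-archimedean setting. Temkin \cite{Tem16} constructed a natural metric on the canonical bundle, and Stevenson \cite{Ste19} proved an extension theorem on the Berkovich unit disc. We are not aware of an analogue of Berndtsson's theorem over a $p$-adic field. The obvious attempt is to take the direct image on an integral model. It meets two obstacles: semistable models are not known to exist, and direct images of relative canonical bundles need not be nef in characteristic $p$ \cite{MB81}. In this paper, we define a different norm and we prove both theorems for it.

Let $K$ be a complete algebraically closed extension of $\Q_p$, for example $K=\C_p$. Let $X$ be a smooth projective variety of pure dimension $n$ over $K$ and let $L$ be an ample line bundle with a continuous metric. On the \'etale site of the analytification, the local sections of $M:=L^{-1}$ of norm $<r$ form a subsheaf $M^{<r}$. For $\xi\in H^n(X,M)$, we set
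\[
\|\xi\|:=\inf\bigl\{r>0 \bigm| \xi \text{ lies in the image of } H^n(X_\et,M^{<r})\bigr\}.
\]
In words, $\|\xi\|$ measures how small an \'etale cocycle representing $\xi$ can be. We will see that this is a norm. By Serre duality, we get a dual norm on $H^0(X,\omega_X\otimes L)$. We call both the \emph{adjoint norm}. It is our replacement for the $L^2$-norm.

Norms on the geometric fibres of a vector bundle $E$ induce a metric on $\Ocal_{\P(E)}(1)$. We call them continuous or semipositive if this metric has the corresponding property. Over $\C$, this is semipositivity in the sense of Griffiths. Our main result is the following.

\begin{thm}\label{main}
Let $f\colon X\to S$ be a smooth morphism of smooth projective varieties over $K$ and let $L$ be an ample line bundle on $X$ with a continuous semipositive metric. Then the adjoint norms of the fibres define a continuous semipositive metric on $E:=f_*(\omega_{X/S}\otimes L)$ in the sense of Zhang.
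\end{thm}

In Theorem \ref{global}, we allow $L$ to be only relatively ample. There is also a local version for analytic families, with a stronger conclusion. We call a metric on a relatively ample line bundle \emph{semipositive over $S$} if every point of the Berkovich space $S$ has an affinoid neighborhood $U$ such that the metric is a uniform limit of Fubini--Study metrics on the preimage of $U$ (see \ref{FS}). Note that this is a condition on the total space and not just on the fibres.

\begin{thm}\label{local intro}
Let $f\colon X\to S$ be a smooth proper morphism of rigid analytic spaces over $K$ with $S$ normal. Let $L$ be a relatively ample line bundle with a metric which is semipositive over $S$. Then the adjoint norms on $E=f_*(\omega_{X/S}\otimes L)$ and the induced metric on $\det E$ are continuous and semipositive over $S$.

More precisely, every point of $S$ has an affinoid neighborhood $U$ with the following property. For every $\ve>0$, there are a finite surjective morphism $U'\to U$ and sections $u_1,\dots,u_q$ of the pull-back of $E$ to $U'$ such that
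\[
(1-\ve)\|\xi\|\le \max_i|\langle u_i,\xi\rangle|\le\|\xi\|
\]
for all $\xi$ in all geometric fibres of $E^\vee$ over $U'$.
\end{thm}

The second statement says that, up to $\ve$ and a finite cover, $E$ is a metric quotient of a trivial bundle. Our extension theorem reads as follows.

\begin{thm}\label{OT intro}
Let $L$ and $H$ be ample line bundles with continuous metrics on a smooth projective variety $X$ over $K$, and assume that the metric of $L$ is semipositive. Let $\sigma\in H^0(X,H)$ with $\|\sigma\|\le 1$ define a smooth divisor $D$. For every $u\in H^0(D,\omega_D\otimes L)$ and every $\ve>0$, there is $\tilde u\in H^0(X,\omega_X\otimes H\otimes L)$ with
\[
{\rm Res}_D(\tilde u/\sigma)=u\qquad\text{and}\qquad\|\tilde u\|\le(1+\ve)\|u\|.
\]
\end{thm}

The constant $1$ cannot be improved (Remark \ref{optimal}).

For a family of curves of genus $\ge2$, stable reduction provides a canonical semipositive metric on $\omega_{X/S}$. In higher dimension, the K\"ahler--Einstein metrics serve this purpose over $\C$ by a theorem of Schumacher \cite{Schu12}. Theorem \ref{local intro} gives a $p$-adic construction which does not use stable reduction.

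\begin{thm}\label{canonical intro}
Let $m\ge2$. On every smooth projective variety $Y$ over a complete algebraically closed extension of $K$, with $\omega_Y$ ample and $\omega_Y^{\otimes m}$ globally generated, there is a canonical continuous metric on $\omega_Y$. It is compatible with isomorphisms and with field extensions. For every smooth proper family $X\to S$ of such varieties over a normal base, these metrics form a continuous metric on $\omega_{X/S}$ which is semipositive over $S$.
\end{thm}

Let us explain the proofs. The adjoint norm of $\xi$ is an infimum, and hence it is upper semicontinuous in families (Section \ref{section norms}). By $p$-adic Poincar\'e duality, it is also the supremum of the pairings of $\xi$ with integral classes of degree $n$ with values in $L$. In Section \ref{section vanishing}, we show that semipositivity forces the integral cohomology of $L$ to vanish almost in degrees $>n$, even over a perfectoid base. So the integral classes on a fibre are generated by classes on the whole family. In Section \ref{section local}, we turn these classes into the sections $u_i$. In Section \ref{section extension}, we prove Theorem \ref{OT intro} and we apply it to the fibre powers of $X$ to get Theorem \ref{main}. The results from $p$-adic geometry which we use are stated in Appendix \ref{appendix}. The deepest are due to Scholze \cite{Sch13a}, Bhatt--Scholze \cite{BS22} and Zavyalov \cite{Zav25}.

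Several of our ideas have precedents. For the trivial line bundle, our definition gives the Hodge--Tate integral structure, which is familiar for abelian varieties \cite{PS16}. Bhatt \cite{Bha20} proved Kodaira vanishing up to finite covers in mixed characteristic by working on the affine cone. Corollary \ref{duality}(a) belongs to this circle of ideas, and the point of Proposition \ref{vanishing} is the version over a base. Lifting of adjoint sections from divisors in mixed characteristic appears in \cite{BMP23}. In characteristic $p$, Patakfalvi \cite{Pat14} obtained semipositivity from Frobenius stable sections. The use of fibre powers goes back to Viehweg \cite{Vie83}, and we combine it with extension as in \cite{Dem92,DWZZ}. The iteration leading to Theorem \ref{canonical intro} is modelled on the one of Tsuji \cite{Tsu10}.

Unlike \cite{GM19}, we only treat fields of mixed characteristic. We do not treat singular fibres.

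\subsection{Terminology}
The letter $C$ always denotes a complete algebraically closed non-archimedean extension of $K$, with valuation ring $C^\circ$. A module is \emph{almost zero} if it is killed by $K^{\circ\circ}$, and $\approx$ denotes an almost isomorphism. We ignore Tate twists. Varieties are allowed to be disconnected. Smooth varieties and smooth morphisms have pure (relative) dimension.

Rigid spaces are separated, and every point of the associated Berkovich space is assumed to have an affinoid neighborhood. Metrics and neighborhoods refer to the Berkovich space. \'Etale cohomology refers to the associated adic space \cite{Hub96}. The projective bundle $\P(E)$ parametrizes lines in $E^\vee$.

If $f\colon X\to S$ is smooth and proper of relative dimension $n$ and $L$ is relatively ample, then Kodaira vanishing shows that $E=f_*(\omega_{X/S}\otimes L)$ is a vector bundle with dual $R^nf_*L^{-1}$, and that both commute with base change.

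\section{Adjoint norms}\label{section norms}

In this section, we establish the properties of the adjoint norm which hold for all continuous metrics. At the end, we prove upper semicontinuity in families.

\begin{art}\label{FS}
A \emph{Fubini--Study metric} on $L$ is given by finitely many global sections $s_i$ of a power $L^{\otimes b}$ without common zero, and it is characterized by $\max_i\|s_i\|\equiv1$. It is a semipositive piecewise $\Q$-linear metric in the sense of \cite{GM19}. Conversely, a continuous semipositive metric on an ample line bundle over a projective variety is a uniform limit of Fubini--Study metrics \cite[\S7]{BE21}.
\end{art}

\begin{art}\label{unit ball}
Let $M$ be a line bundle with a continuous metric on a rigid space $X$. We denote by $M^{<r}$ the sheaf on $X_\et$ of sections which have norm $<r$ at all Berkovich points. If the metric is piecewise $\Q$-linear, then $M$ has \'etale locally a frame of norm $1$, because extracting roots of units is \'etale in characteristic $0$. These frames generate an invertible $\Ocal_X^+$-module $M^+\subset M$, and $M^{<1}=K^{\circ\circ}M^+$.
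\end{art}

\begin{definition}
Let $X$ be smooth and projective of dimension $n$ over $C$, let $L$ be a line bundle with a continuous metric and let $M=L^{-1}$. For $\xi\in H^n(X,M)=H^n(X_\et,M)$, we define $\|\xi\|$ as the infimum of all $r>0$ such that $\xi$ maps to zero in $H^n(X_\et,M/M^{<r})$.
\end{definition}

This agrees with the definition in the introduction. It is an ultrametric seminorm, and it is finite since $X$ is quasicompact. For a model metric, $\|\xi\|$ is the infimum of all $|b|$ such that $b^{-1}\xi$ lifts to $H^n(X,M^+)$.

\begin{prop}\label{basic}
The seminorm has the following properties.
\begin{itemize}
\item[(a)] If two metrics on $L$ differ at most by a factor $c$, then so do the seminorms.
\item[(b)] If $L$ is ample, then it is a norm.
\item[(c)] For an extension $C'/C$, the seminorm of $X_{C'}$ is the scalar extension of the one of $X$.
\item[(d)] For a second pair $(X',L')$, we have $\|\xi\boxtimes\xi'\|=\|\xi\|\cdot\|\xi'\|$ on $X\times X'$.
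\end{itemize}
\end{prop}

\begin{proof}
Part (a) is clear. Since model metrics are dense in the continuous metrics \cite{GM19}, we may assume that all metrics are model metrics.

We choose a pro-\'etale hypercovering $W_\bullet$ of $X$ by affinoid perfectoid spaces on which $M^+$ is trivial. Let $\widehat M=M\otimes\widehat\Ocal$. Then $\Ccal^\bullet:=\widehat M(W_\bullet)$ is a complex of Banach spaces for the supremum norms, and it computes $H^*(X_\proet,\widehat M)$. By \ref{A perfectoid}(a), its unit balls almost compute the cohomology of $\widehat M^+$. As $\widehat M/\widehat M^+=M/M^+$, we conclude that $\|\xi\|$ is the infimum of the norms of the cocycles in $\Ccal^n$ which represent the image of $\xi$.

By \ref{A HT}, there is a spectral sequence $H^i(X,\Omega^j_X\otimes M)\Rightarrow H^{i+j}(X_\proet,\widehat M)$. Hence $H^n(\Ccal^\bullet)$ is finite dimensional. It follows that the space $B^n$ of coboundaries is closed, and so the quotient seminorm on $H^n(\Ccal^\bullet)$ is a norm. The kernel of $H^n(X,M)\to H^n(\Ccal^\bullet)$ comes from the groups $H^i(X,\Omega_X^j\otimes M)$ with $i+j=n-1$. If $L$ is ample, they vanish by the Akizuki--Nakano theorem. This proves (b).

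By \ref{A perfectoid}(b), the hypercovering $W_\bullet\times_CC'$ of $X_{C'}$ gives the complex $\Ccal^\bullet\hat\otimes_CC'$. Scalar extension of Banach spaces preserves subspace norms and quotient norms, which proves (c).

In the same way, the product hypercovering of $X\times X'$ gives a complex which is homotopy equivalent to $\Ccal^\bullet\hat\otimes\Ccal'^\bullet$ by the Eilenberg--Zilber maps, and these have norm $\le1$. This yields $\le$ in (d). The projection from the part of total degree $n+n'$ to $(\Ccal^n/B^n)\hat\otimes(\Ccal'^{n'}/B'^{n'})$ has norm $\le1$ and kills the coboundaries. As the tensor product norm is multiplicative on pure tensors, we get $\ge$.
\end{proof}

In a family, (c) shows that the norm of a class at a Berkovich point of the base does not depend on the choice of a geometric point above it.

\begin{lem}\label{spreading}
Let $f\colon X\to S$ be smooth and projective of relative dimension $n$ with $S$ affinoid. Let $M$ be a line bundle on $X$ with a continuous metric and let $\xi\in H^n(X,M)$. Assume that $\|\xi(s)\|<r$ for a Berkovich point $s$ of $S$.
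\begin{itemize}
\item[(a)] There is an \'etale neighborhood $V$ of $s$ such that $\xi|_{X_V}$ lifts to $H^n(X_V,M^{<r})$.
\item[(b)] We have $\|\xi(s')\|\le r$ for all $s'$ in a neighborhood of $s$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Fcal=M/M^{<r}$. Its stalk at a geometric point $x\colon\Spa(C,C^+)\to X$, with $C$ the completed algebraic closure of the residue field, is the quotient of the line $x^*M$ by the open ball of radius $r$. This does not depend on $C^+$, so $\Fcal$ is overconvergent. The same description shows that $\Fcal$ restricts to the analogous sheaf on the geometric fibre $X_{\bar s}$. By \ref{A etale}, we have
\[
\varinjlim_V H^n(X_V,\Fcal)=(R^nf_*\Fcal)_{\bar s}=H^n(X_{\bar s},M/M^{<r}).
\]
The image of $\xi$ on the right is zero, which proves (a).

The sheaf $R^nf_*\Fcal$ is overconvergent as well. Hence the locus in the adic space where the section defined by $\xi$ vanishes is open and stable under specialization. Such a set is the preimage of an open subset of the Berkovich space. This proves (b).
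\end{proof}

\section{A vanishing theorem}\label{section vanishing}

Here we use semipositivity of the metric. We prove a vanishing theorem over a perfectoid base. Its special case over a point leads to a second description of the adjoint norm.

\begin{prop}\label{vanishing}
Let $U=\Spa(A,A^\circ)$ be affinoid over $K$ and let $\pi\colon X\to\P^n_U$ be a finite morphism. Let $L$ be a line bundle on $X$ with $L^{\otimes m}\cong\pi^*\Ocal(1)$ for some $m$ prime to $p$, endowed with an arbitrary Fubini--Study metric. Let $T'\to T$ be a morphism of affinoid perfectoid spaces over $U$ and let $a$ be a power of $p$.
\begin{itemize}
\item[(a)] We have $H^i(X_T,L^+/a)\approx0$ for $i>n$.
\item[(b)] We have $\RG(X_T,L^+/a)\otimes^{\mathbb L}_{\Ocal^+(T)/a}\Ocal^+(T')/a\approx\RG(X_{T'},L^+/a)$.
\end{itemize}
\end{prop}

We stress that $\pi$ is not assumed to be related to the metric.

\begin{proof}
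Both statements are stable under extensions and direct summands. In particular, we may assume $a=p$.

\emph{Step 1. Reduction to $m=1$.} We pull $X$ back by the map $\P^n\to\P^n$ which raises the coordinates to the $m$-th power. Then $L\otimes\Ocal(-1)$ has trivial $m$-th power, and so it becomes trivial on a $\mu_m$-torsor. The result is a finite flat morphism $g\colon X'\to X$ of degree $m^{n+1}$, where $X'$ is finite over $\P^n_U$ and $g^*L$ is the pull-back of $\Ocal(1)$. The trace shows that $\Z/p$ is a direct summand of $g_*\Z/p$. Hence $L^+/p$ is a direct summand of $(g_*\Z/p)\otimes L^+/p=g_*((g^*L)^+/p)$. So we may assume $m=1$.

\emph{Step 2. Reduction to a torus orbit.} The stratification of $\P^n$ by torus orbits gives a finite filtration of $L^+/p$. Its graded pieces are the extensions by zero from the preimages of the orbits. The orbit closures are projective spaces of dimension $\le n$. Hence it is enough to prove (a) and (b) for $j_!L^+/p$, where $j$ is the inclusion of $\{z\ne0\}$ and $z=z_0\cdots z_n$ is the product of the homogeneous coordinates.

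\emph{Step 3. Passage to a tower.} Let $X_e$ be the pull-back of $X_T$ by the $p^e$-th power map of $\P^n$, and let $X_\infty=\varprojlim X_e$. The finite map $X_e\to X_T$ is a $(\Z/p^e)^n$-torsor over $\{z\neq0\}$, and our sheaf is zero elsewhere. Hence Galois descent holds on all stalks. In the limit, we get
\[
\RG(X_T,j_!L^+/p)=\RG\bigl(\Z_p^n,\RG(X_\infty,j_!L^+/p)\bigr).
\]
The cohomology of $\Z_p^n$ is computed by a Koszul complex of length $n$. So it remains to show that $\RG(X_\infty,j_!L^+/p)$ is almost concentrated in degree $0$ and satisfies base change.

\emph{Step 4. The cone.} The affine cone $\Spec\bigoplus_{k\ge0}H^0(X,L^{\otimes k})$ is finite over $\Spec A[z_0,\dots,z_n]$. The sections $s_i$ defining the metric are functions on it. Let $Y$ be the locus $\{\max_i|s_i|\le1\}$ in its analytification. After multiplying the $z_i$ by a constant, we may assume $\|z_i\|\le1$. Then $Y$ is a Weierstrass domain in an affinoid space which is finite over the closed unit polydisc over $U$.

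Let $Y_\infty$ be obtained from $Y_T$ by adjoining compatible $p$-power roots of $z_0,\dots,z_n$. It is a rational subset of a space which is finite over the perfectoid polydisc over $T$. By \ref{A perfectoid}(c), it is affinoid perfectoid. By \ref{A perfectoid}(d), the locus $Z_\infty=\{z=0\}$ in $Y_\infty$ is affinoid perfectoid and $\Ocal^+(Y_\infty)\to\Ocal^+(Z_\infty)$ is almost surjective. We write $j$ for the inclusion of $\{z\ne0\}$ in any of our spaces. Then \ref{A perfectoid}(a) gives
\begin{equation}\label{kernel}
\RG(Y_\infty,j_!\Ocal^+/p)\approx\ker\bigl(\Ocal^+(Y_\infty)/p\to\Ocal^+(Z_\infty)/p\bigr).
\end{equation}
This lies in degree $0$, and it satisfies base change by \ref{A perfectoid}(b).

\emph{Step 5. Comparison.} On $X_\infty$, we have the metrized line bundles $L^{\otimes w}=\Ocal(w)$ for $w\in\Z[1/p]$. Let $\rho\colon D_\infty\to X_\infty$ be the limit of the closed unit disc bundles in the $\Ocal(-1/p^e)$. The functions $z_i^{1/p^e}$ define a proper map $D_\infty\to Y_\infty$ which is an isomorphism over $\{z\ne0\}$. Hence $\RG(D_\infty,j_!\Ocal^+/p)$ agrees with \eqref{kernel}.

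The geometric fibres of $\rho$ are perfectoid discs. Checking on stalks, we see that
\[
\bigoplus_{w\in\Z[1/p],\ w>0}j_!(L^{\otimes w})^+/p\ \approx\ R\rho_*\,j_!\Ocal^+/p,
\]
where $w=0$ is missing because $z$ vanishes on the zero section. The summand $w=1$ shows that $\RG(X_\infty,j_!L^+/p)$ is almost a direct summand of \eqref{kernel}, naturally in $T$.
\end{proof}

In the next statement, we use the trace from \ref{A trace}. It is defined only after multiplication by an element of $K^{\circ\circ}$. As this element may have absolute value arbitrarily close to $1$, it does not affect suprema, and we omit it from the notation. For $x\in C^\circ/a$, the number $\max(|x|,|a|)$ is well defined.

\begin{cor}\label{duality}
Let $X$ be smooth and projective of dimension $n$ over $C$. Let $L$ be ample with a Fubini--Study metric and let $M=L^{-1}$.
\begin{itemize}
\item[(a)] We have $H^i(X,M/M^+)\approx0$ for $i<n$.
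\item[(b)] Let $a$ be a power of $p$ and let $\xi^+\in H^n(X,M^+)$ have image $\xi\in H^n(X,M)$. Then
\[
\max(\|\xi\|,|a|)=\sup_{\eta\in H^n(X,L^+/a)}\max\bigl(|\tr(\eta\cup\xi^+)|,|a|\bigr).
\]
\end{itemize}
\end{cor}

\begin{proof}
Proposition \ref{vanishing} applies over $C$ with $U=T=\Spa(C,C^\circ)$. So $\RG(X,L^+/a)$ lies almost in degrees $\le n$. By \ref{A duality}, the complex $\RG(X,M^+/a)$ lies almost in degrees $\ge n$, and
\begin{equation}\label{hom}
H^n(X,M^+/a)\approx{\rm Hom}\bigl(H^n(X,L^+/a),C^\circ/a\bigr).
\end{equation}
Since $M/M^+$ is the direct limit of the sheaves $M^+/a$, we get (a). In particular, the torsion of $H^n(X,M^+)$ is almost zero.

Let $|a|\le|b|\le1$. By \eqref{hom}, all $\tr(\eta\cup\xi^+)$ have absolute value $\le|b|$ if and only if $(a/b)\xi^+$ is almost zero in $H^n(X,M^+/a)$. This means that $(a/b)\xi^+$ is almost divisible by $a$ in $H^n(X,M^+)$. As there is almost no torsion, it is equivalent that $\xi^+$ is almost divisible by $b$, and also that $\|\xi\|\le|b|$. This proves (b).
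\end{proof}

\section{Semipositivity of direct images}\label{section local}

We will first prove Theorem \ref{local intro}. Then we will use it to construct canonical metrics.

\begin{art}\label{small}
Let $f\colon X\to S$ and $L$ be as in Theorem \ref{local intro} and let $n$ be the relative dimension. A connected affinoid domain $U$ of $S$ is called \emph{small} if $E|_U$ is free and if $n+1$ sections of some $L^{\otimes m}$, with $m$ prime to $p$, define a finite morphism $X_U\to\P^n_U$. This notion does not involve the metric.

The small domains form a basis of neighborhoods of any $s\in S$. Indeed, for large $m$ the bundle $L^{\otimes m}$ is generated by finitely many sections over an affinoid neighborhood of $s$. Then $n+1$ general $K$-linear combinations have no common zero on the fibre over $s$. By properness, the same holds over a neighborhood of $s$. The resulting morphism is finite as $L$ is relatively ample.
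\end{art}

\begin{thm}\label{local}
Assume that $U$ is small and that the metric of $L$ is a uniform limit of Fubini--Study metrics on $X_U$. Then $U$ has the property stated in Theorem \ref{local intro}. Moreover, the metrics on $\Ocal_{\P(E)}(1)$ and on $\det E$ are uniform limits of Fubini--Study metrics over $U$.
\end{thm}

\begin{proof}
We may assume $S=U=\Spa(A,A^\circ)$, where $A$ is a normal domain. By Proposition \ref{basic}(a), we may assume that $L$ has a Fubini--Study metric. Let $M=L^{-1}$. We choose an $A$-basis $\xi_1,\dots,\xi_r$ of $E^\vee=H^n(X,M)$. After scaling, the $\xi_i$ lift to classes $\xi_i^+\in H^n(X,M^+)$. Let $e_1,\dots,e_r$ be the dual basis of $E$.

For $\xi=\sum c_i\xi_i(s)$ in a geometric fibre of $E^\vee$, we set $\|\xi\|_0=\max|c_i|$. Then $h:=\|\xi\|/\|\xi\|_0$ is a function on the compact space $\P(E)$ with values in $(0,1]$, by Proposition \ref{basic}(b). Applying Lemma \ref{spreading}(b) to the tautological class over the affinoid charts of $\P(E)$, we see that $h$ is upper semicontinuous.

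\emph{Step 1. A perfectoid cover.} Let $B$ be the integral closure of $A^\circ$ in an algebraic closure of the fraction field of $A$. Its $p$-adic completion is a perfectoid ring. It defines an affinoid perfectoid space $T$ with $\Ocal^+(T)/a=B/a$ for every power $a$ of $p$. This space is the limit of the normalizations of $U$ in the finite Galois extensions of its function field. Every $s\in U(C)$ lifts to a point $t\in T(C)$.

We fix $a$. Let $\Phi$ be the set of all $u\in E\otimes_AB[1/p]$ such that
\[
|\langle u(t),\xi\rangle|\le\max(\|\xi\|,|a|\,\|\xi\|_0)
\]
for all $C$, all $t\in T(C)$ and all $\xi$ in the fibre of $E^\vee$ at $t$. This set is stable under the Galois group and it contains the sections $ae_i$.

\emph{Step 2. Construction of sections.} We claim that for all such $t$ and $\xi$, we have
\begin{equation}\label{sup}
\sup_{u\in\Phi}|\langle u(t),\xi\rangle|=\max(\|\xi\|,|a|\,\|\xi\|_0).
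\end{equation}
For $\eta\in H^n(X_T,L^+/a)$, we choose $F_i\in B$ lifting the relative trace $\tr(\eta\cup\xi_i^+)\in B/a$, and we set $u_\eta=\sum F_ie_i$. Let $\xi=\sum c_i\xi_i(t)$ with $\|\xi\|_0=1$. It has the lift $\xi^+=\sum c_i\xi_i^+(t)$ on the fibre $X_t$. Since the trace commutes with base change, we get
\[
\langle u_\eta(t),\xi\rangle\equiv\tr(\eta(t)\cup\xi^+)\pmod a.
\]
Corollary \ref{duality}(b) shows that $u_\eta\in\Phi$. By Proposition \ref{vanishing}(a) and (b), we have
\[
H^n(X_T,L^+/a)\otimes_BC^\circ\approx H^n(X_t,L^+/a).
\]
So the classes $\eta(t)$ almost generate the right hand side, and they suffice to compute the supremum in Corollary \ref{duality}(b). Together with the sections $ae_i$, this proves \eqref{sup}.

\emph{Step 3. Descent to $U$.} Let $u\in\Phi$ and let $u^{(1)},\dots,u^{(d)}$ be its Galois conjugates. As $A$ is normal, their elementary symmetric functions $\gamma_j$ lie in ${\rm Sym}^jE$, and so they are sections of $\Ocal_{\P(E)}(j)$. The Newton polygon gives
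\begin{equation}\label{newton}
\max_{1\le i\le d}|\langle u^{(i)}(t),\xi\rangle|=\max_{1\le j\le d}|\gamma_j(\xi)|^{1/j}.
\end{equation}
Dividing by $\|\xi\|_0$, we obtain a continuous function $h_u$ on $\P(E)$. By \eqref{sup}, we have $\max(h,|a|)=\sup_{u\in\Phi}h_u$. Hence $\max(h,|a|)$ is lower semicontinuous and therefore continuous. Letting $a\to0$, we see that $h$ is continuous.

\emph{Step 4. Conclusion.} As $h$ is continuous and positive, we may choose $a$ with $|a|\le\min h$. Then $h=\sup h_u$. By compactness, there is a finite Galois stable subset $\{u_1,\dots,u_q\}$ of $\Phi$ with $\max_ih_{u_i}\ge(1-\ve)h$. These sections are defined over a finite cover $U'$ of $U$, and they satisfy the inequalities of Theorem \ref{local intro}.

By \eqref{newton}, the function $\max_i|\langle u_i,\xi\rangle|$ comes from a Fubini--Study metric on $\Ocal_{\P(E)}(1)$, defined by suitable powers of the sections $\gamma_j$. The norm which it induces on $\det E^\vee$ is given by the maximum of the wedge products $u_{i_1}\wedge\dots\wedge u_{i_r}$. These form a finite Galois stable set of sections of $\det E$ over $U'$. So the argument of Step 3 shows that they define a Fubini--Study metric over $U$. Letting $\ve\to0$ proves the last claim.
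\end{proof}

Theorem \ref{local intro} follows from \ref{small} and Theorem \ref{local}. For $L=\omega_{X/S}^{-1}$, we get a $p$-adic form of Pr\'ekopa's theorem. Over $\C$, the corresponding statement is the plurisubharmonicity of $-\log\int_{X_s}e^{-\phi}$.

\begin{cor}
Let $X\to S$ be a smooth proper family of connected Fano varieties over a normal base, with a metric on $\omega_{X/S}^{-1}$ which is semipositive over $S$. Let $\|1\|_s$ be the adjoint norm of $1\in H^0(X_s,\Ocal)$. Then $s\mapsto-\log\|1\|_s$ is locally a uniform limit of functions $\frac1k\log\max_i|g_i|$ with $g_i$ analytic. \qed
\end{cor}

\begin{proof}[Proof of Theorem \ref{canonical intro}]
A continuous metric $\phi$ on $\omega_Y$ induces a metric on $L=\omega_Y^{\otimes(m-1)}$, and hence an adjoint norm on $H^0(Y,\omega_Y^{\otimes m})$. This norm induces a quotient metric on $\omega_Y^{\otimes m}$. Let $\beta(\phi)$ be its $m$-th root. By Proposition \ref{basic}(a), the map $\beta$ contracts the logarithmic uniform distance by the factor $(m-1)/m$. We define the canonical metric as its unique fixed point. Uniqueness and Proposition \ref{basic}(c) give the compatibilities.

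Now let $X\to S$ be a family and let $U$ be small for $L=\omega_{X/S}^{\otimes(m-1)}$. We choose a Fubini--Study metric $\phi_0$ on $\omega_{X/S}$ over $U$, and we define $\phi_{k+1}=\beta(\phi_k)$ fibre by fibre. Then $\phi_{k+1}^{\otimes m}$ is the pull-back of the metric of $\Ocal_{\P(E)}(1)$ by the natural morphism $X_U\to\P(E)$. By induction, Theorem \ref{local} shows that every $\phi_k$ is a uniform limit of Fubini--Study metrics on $X_U$. The contraction factor is the same on all fibres. So the $\phi_k$ converge uniformly on $X_U$ to the family of canonical metrics.
\end{proof}

\section{The extension theorem and global semipositivity}\label{section extension}

Zhang's notion of semipositivity requires a global approximation, so Theorem \ref{main} does not follow formally from Theorem \ref{local intro}. We will produce the necessary global sections with the extension theorem, which we prove first in dual form.

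\begin{prop}\label{OT dual}
In the situation of Theorem \ref{OT intro}, let $d=\dim X$ and let
\[
\delta\colon H^{d-1}(D,L^{-1})\longrightarrow H^d(X,L^{-1}\otimes H^{-1})
\]
be the connecting homomorphism defined by $\sigma$. Then $\|\delta\xi\|\ge\|\xi\|$ for all $\xi$.
\end{prop}

\begin{proof}
By approximation, we may assume that $L$ has a Fubini--Study metric and that $H$ has a model metric, still with $\|\sigma\|\le1$. Let $M=L^{-1}$ and $M'=M\otimes H^{-1}$. Let $Q$ be the cone of the map $M'/M'^+\to M/M^+$ given by $\sigma$. The cone of $M'\to M$ is $M|_D$, so there is a map $M|_D\to Q$. Restriction to $D$ gives a map $Q\to M|_D/(M|_D)^+$, and the composition of the two is the canonical projection.

Assume that $\|\delta\xi\|<1$ and let $\bar\xi$ be the image of $\xi$ in $H^{d-1}(X,Q)$. In the exact sequence
\[
H^{d-1}(X,M/M^+)\longrightarrow H^{d-1}(X,Q)\longrightarrow H^d(X,M'/M'^+),
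\]
the class $\bar\xi$ maps to the image of $\delta\xi$, which is zero. The first group is almost zero by Corollary \ref{duality}(a). Hence $\bar\xi$ is almost zero, and so is the image of $\xi$ in $H^{d-1}(D,M/M^+)$. This means $\|\xi\|\le1$. The claim follows by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{OT intro}]
Under Serre duality, the transpose of $\delta$ is $\tilde u\mapsto\pm{\rm Res}_D(\tilde u/\sigma)$. By Proposition \ref{OT dual}, the section $u$ defines a linear form of norm $\le\|u\|$ on the image of $\delta$. On a finite dimensional ultrametric normed space, a linear form extends from any subspace with a loss of at most a factor $1+\ve$.
\end{proof}

\begin{rem}\label{optimal}
Let $X=\P^1$, let $L=H=\Ocal(1)$ with the standard metric and let $\sigma=z_0$. The class $\xi=1/z_1$ on the point $D$ has norm $1$. Its image $\delta\xi$ is represented by the \v Cech cocycle $\pm1/(z_0z_1)$ on $\{|z_0|=|z_1|\}$, so $\|\delta\xi\|\le1$. Hence every extension satisfies $\|\tilde u\|\ge\|u\|$.
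\end{rem}

\begin{art}\label{setup}
From now on, $f\colon X\to S$ is a smooth morphism of relative dimension $n$ between smooth projective varieties, and $m=\dim S$. Let $L$ be a relatively ample line bundle with a continuous semipositive metric in the sense of Zhang. In particular, $L$ is nef. We fix a very ample line bundle $H$ on $S$ with a Fubini--Study metric, and we denote its pull-backs by $H$ again.

For every $j\ge1$, the bundle $L^{\otimes j}\otimes H$ is ample, so its metric is a uniform limit of Fubini--Study metrics. Trivializing $H$ locally and letting $j\to\infty$, we see that the metric of $L$ is semipositive over $S$. By Theorem \ref{local intro}, the adjoint norms on $E$ are continuous.

Let $X_k$ be the $k$-fold fibre product of $X$ over $S$. It is smooth and projective, and $L_k:=L^{\boxtimes k}\otimes H$ is ample with a continuous semipositive metric. With $N:=\omega_S\otimes H^{\otimes(m+1)}$, we have
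\[
V_k:=H^0(X_k,\omega_{X_k}\otimes L_k\otimes H^{\otimes m})=H^0(S,E^{\otimes k}\otimes N).
\]
We endow $V_k$ with the adjoint norm of the total space $X_k$. We also fix a continuous metric on $N$.
\end{art}

\begin{lem}\label{Bergman}
Let $s\in S(C)$ and $\ve>0$. There is $c>0$ such that, for all $k\ge1$ and all $\xi\in E_s^\vee$,
\[
c^{-1}\|\xi\|^k\le\sup_{u\in V_k,\ \|u\|\le1}\|\langle u(s),\xi^{\otimes k}\rangle\|\le c\,(1+\ve)^k\|\xi\|^k .
\]
\end{lem}

\begin{proof}
By Proposition \ref{basic}(c), we may assume $C=K$. By Bertini's theorem, there are sections $\sigma_1,\dots,\sigma_m$ of $H$ of norm $\le1$ which vanish at $s$ and whose successive zero loci are smooth of the expected dimension. The last one is a finite set $Z$. Extending by zero to the other fibres over $Z$ and composing the $m$ connecting homomorphisms, we get a map
\[
\delta\colon H^{nk}(X_{k,s},L_k^{-1})\longrightarrow H^{nk+m}(X_k,L_k^{-1}\otimes H^{-m})=V_k^\vee .
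\]
Up to sign, its transpose is the evaluation at $s$ followed by the residue isomorphism $N_s\cong H_s$, which does not depend on $k$. We fix a frame $\tau$ of $H^{-1}$ near $s$ with $\|\tau\|<1$. Then the supremum in the lemma is $\|\delta(\xi^{\otimes k}\otimes\tau)\|$ up to a constant factor. The lower bound follows by applying Proposition \ref{OT dual} $m$ times and then Proposition \ref{basic}(d).

For the upper bound, we choose a basis $\xi_1,\dots,\xi_r$ of $E_s^\vee$ with $\|\xi_i\|<1$ and with $\max|c_i|\le(1+\ve)\|\sum c_i\xi_i\|$ for all $c_i\in K$. We extend the $\xi_i$ to local sections of $E^\vee$. An \'etale neighborhood of the $K$-point $s$ has a section near $s$. So Lemma \ref{spreading}(a) gives an affinoid open subset $j\colon V\hookrightarrow S$ containing $s$ such that every $\xi_i$ lifts to $H^n(X_V,(L^{-1})^{<1})$. We may assume that $V\cap Z=\{s\}$ and that $\|\tau\|<1$ on $V$. For every multi-index $I=(i_1,\dots,i_k)$, cup products show that $\xi_I:=\xi_{i_1}\otimes\dots\otimes\xi_{i_k}\otimes\tau$ lifts to a class
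\[
\xi_I^+\in H^{nk}\bigl(X_{k,V},(L_k^{-1})^{<1}\bigr).
\]

Let $\Kcal^+$ be the Koszul complex of $\sigma_1,\dots,\sigma_m$ on $S_\et$ whose terms are sums of the sheaves $(H^{-i})^+$. Then $\Kcal^+[1/p]$ is a resolution of $\Ocal_Z$. As $S$ is quasicompact, we get
\[
H^0(S,j_!j^*\Kcal^+)[1/p]=H^0(S,j_!j^*\Ocal_Z)=K .
\]
Hence some $b\in K^\times$ lifts to a class $e\in H^0(S,j_!j^*\Kcal^+)$, and $b$ is independent of $k$ and $I$. The cup product of the pull-back of $e$ with $\xi_I^+$ is a class on all of $X_k$, since $e$ has coefficients in an extension by zero from $V$. Applying the projection $\Kcal^+\to(H^{-m})^+[m]$, we obtain a class in
\[
H^{nk+m}\bigl(X_k,(L_k^{-1}\otimes H^{-m})^{<1}\bigr).
\]
After inverting $p$, the cup product is $b\,\xi_I(s)$ and the projection induces $\pm\delta$. Therefore $\|\delta(\xi_I(s))\|\le|b|^{-1}$. Expanding $\xi^{\otimes k}$ in our basis gives the upper bound.
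\end{proof}

\begin{thm}\label{global}
In the situation of \ref{setup}, the metric on $\Ocal_{\P(E)}(j)\otimes H$ is a continuous semipositive metric in the sense of Zhang for every $j\ge1$. If $E$ is ample, then the same holds for the metric on $\Ocal_{\P(E)}(1)$.
\end{thm}

\begin{proof}
We fix $\ve>0$. Every $u\in V_k$ with $\|u\|\le1$ defines a section $\bar u$ of $\Ocal_{\P(E)}(k)\otimes N$. By continuity, the compact space $\P(E)$ is covered by finitely many affinoid domains $W$ on which $N$ is trivial and on which $\Ocal(1)$ has a frame with norm between $(1+\ve)^{-1}$ and $1+\ve$. An analytic function on $W$ takes its maximum on the finite Shilov boundary of $W$. We apply the upper bound of Lemma \ref{Bergman} at these finitely many points. This gives a constant $c_1$, independent of $k$ and $u$, with
\[
\sup_{\P(E)}\|\bar u\|\le c_1(1+\ve)^{3k}.
\]
By the lower bound, for every $y\in\P(E)$ there is $c(y)>0$ such that for every $k$ some $\bar u$ satisfies $\|\bar u(y)\|\ge c(y)$.

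We choose $l_0$ such that $H^{\otimes l_0}\otimes N^{-1}$ is globally generated. Let $b$ be the degree of the sections defining the metric of $H$, and let $l\in l_0+b\,\Z_{>0}$. Multiplying fixed generators of $H^{\otimes l_0}\otimes N^{-1}$ by powers of these sections, we get finitely many sections of $H^{\otimes l}\otimes N^{-1}$. The maximum of their norms is bounded above and away from zero, independently of $l$. We multiply them by the sections $\bar u$ for $k=jl$. For $l$ large depending on $y$, this gives a section $s$ of $(\Ocal(j)\otimes H)^{\otimes l}$ with
\[
\sup\|s\|^{1/l}\le(1+\ve)^{4j}\qquad\text{and}\qquad\|s(y)\|^{1/l}>(1+\ve)^{-1}.
\]
The second inequality holds on a neighborhood of $y$. By compactness, finitely many such sections suffice for all points. Raised to a common degree, they define a Fubini--Study metric which differs from the given metric at most by the factor $(1+\ve)^{4j}$. This proves the first claim.

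If $E$ is ample, then $\Ocal(j_0)\otimes H^{-1}$ is ample for some $j_0$, and we choose a Fubini--Study metric on it. Its product with the metric of $\Ocal(j)\otimes H$ is a continuous semipositive metric on $\Ocal(j+j_0)$. As $j\to\infty$, the $(j+j_0)$-th roots converge uniformly to the metric of $\Ocal(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $L$ is ample, then $E$ is ample or zero by a theorem of Mourougane \cite{Mou97}. So the claim is the last part of Theorem \ref{global}.
\end{proof}

\appendix

\section{Cohomology of the integral structure sheaf}\label{appendix}

We state the results from $p$-adic geometry which were used above. Throughout, $a$ is a power of $p$. Limits of rigid spaces and their base changes to perfectoid spaces are formed as diamonds \cite{Sch17}.

\begin{art}\label{A etale}
A locally spatial diamond over $K$ carries an \'etale sheaf $\Ocal^+/a$. Its stalk at a quasi-pro-\'etale geometric point $\Spa(C,C^+)$ is $C^+/a$. It commutes with quasi-pro-\'etale pull-back, in particular with pull-back by finite morphisms and by their limits \cite[\S2]{MW23}. \'Etale cohomology commutes with cofiltered limits of spatial diamonds. The stalks of the higher direct images under a quasicompact quasiseparated morphism are the cohomology groups of the fibres over these geometric points, see \cite[\S2.6]{Hub96} and \cite[\S14, \S16]{Sch17}.

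An \'etale sheaf on a rigid space is \emph{overconvergent} if all specialization maps between its stalks are isomorphisms. This property is preserved by higher direct images under quasicompact quasiseparated morphisms \cite[\S8.2]{Hub96}.
\end{art}

\begin{art}\label{A perfectoid}
Let $W$ be an affinoid perfectoid space over $K$.
\begin{itemize}
\item[(a)] We have $\RG(W,\Ocal^+/a)\approx\Ocal^+(W)/a$, and similarly for $\widehat\Ocal^+$ on the pro-\'etale site \cite{Sch12,Sch13a}.
\item[(b)] For morphisms $W\to T\leftarrow T'$ of affinoid perfectoid spaces, the fibre product is affinoid perfectoid and
\[
\Ocal^+(W)/a\otimes^{\mathbb L}_{\Ocal^+(T)/a}\Ocal^+(T')/a\approx\Ocal^+(W\times_TT')/a .
\]
This is \cite[Proposition 6.18]{Sch12} combined with tilting and the Tor-independence of perfect rings \cite[Lemma 3.16]{BS17}.
\item[(c)] The diamond over $W$ defined by a finite $\Ocal(W)$-algebra is affinoid perfectoid \cite[Theorem 10.11]{BS22}. Rational subsets of $W$ are affinoid perfectoid \cite{Sch12}.
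\item[(d)] For $z\in\Ocal^+(W)$, the locus $Z=\{z=0\}$ is affinoid perfectoid and $\Ocal^+(W)\to\Ocal^+(Z)$ is almost surjective \cite[Theorem 7.4, Remark 7.5]{BS22}.
\end{itemize}
\end{art}

\begin{art}\label{A HT}
Let $X$ be a rigid space over $C$ and let $\nu\colon X_\proet\to X_\et$ be the projection. The affinoid perfectoid objects form a basis of $X_\proet$. An \'etale sheaf has the same cohomology as its pull-back by $\nu$, and $\widehat\Ocal^+/a$ is the pull-back of $\Ocal^+/a$ \cite[\S3, \S4]{Sch13a}. If $X$ is smooth, then $R^j\nu_*\widehat\Ocal\cong\Omega^j_X$ \cite[Proposition 3.23]{Sch13b}.
\end{art}

\begin{art}\label{A trace}
Let $f\colon X\to U$ be smooth and projective of relative dimension $n$ over an affinoid space. The primitive comparison theorem \cite[Corollary 5.11]{Sch13a} states that
\[
R^if_*(\Z/a)\otimes\Ocal^+/a\approx R^if_*(\Ocal^+/a).
\]
By GAGA and the comparison with algebraic \'etale cohomology \cite[\S3.7]{Hub96}, there is a trace $R^{2n}f_*(\Z/a)\to\Z/a$. We obtain an almost morphism
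\[
\tr\colon H^{2n}(X,\Ocal^+/a)\longrightarrow H^0(U,\Ocal^+/a)
\]
which commutes with base change. By \ref{A etale}, it extends to limits of finite covers of $U$.
\end{art}

\begin{art}\label{A duality}
Let $X$ be smooth and projective of dimension $n$ over $C$ and let $\Fcal$ be a locally free $\Ocal^+/a$-module of finite rank on $X_\et$. Then cup product and trace induce
\[
\RG(X,\Fcal^\vee)\approx R{\rm Hom}_{C^\circ/a}\bigl(\RG(X,\Fcal),C^\circ/a\bigr)[-2n].
\]
For $a=p$, this is the almost duality theorem of Zavyalov \cite{Zav25}; see also \cite{Man22}. The normalization of the trace is irrelevant, since on a connected $X$ any two traces which are almost isomorphisms differ by an almost automorphism of $C^\circ/p$. For general $a$, the statement can be checked after derived reduction modulo $p$.
\end{art}

\end{document}
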